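\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\mass}{\mathbf{m}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\no}[1]{{:}#1{:}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Massive field theories on vacuum modules]
{Massive field theories and action of the Poincar\'e group on vacuum modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a unitary vertex subalgebra of the even part of a system of free
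fermions. With respect to $V$, each fermion is a primary field of some weight
$h$. When $0<h<1/2$, the perturbation by this field is described by a
light-front Hamiltonian, which is a quadratic form on $V$.

We prove that this form is positive and closable, and that the evolution it
generates is causal. The completion of $V$ thus becomes the space of states of a
local relativistic field theory in two dimensions, in which the elements of $V$
are Wightman fields. We also give explicit lower bounds for the mass gap.
The examples include the sine-Gordon model for all $0<\beta^2<4\pi$, the Ising
model in a magnetic field, the $\Phi_{1,2}$ and $\Phi_{2,2}$ perturbations of all
unitary minimal models, and the $SU(N)$ WZW models perturbed by
$\mathrm{tr}\,g$. For the sine-Gordon model we show that the quantum KdV
charges are conserved, and that there is an isolated one-particle mass shell
when $\beta^2<2\pi(3-\sqrt3)$.
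\end{abstract}

\maketitle

\section{Introduction}

We begin with Zamolodchikov's picture of massive models in two dimensions
\cite{Z}. Such a model is a conformal field theory perturbed by a relevant
field, and its local operators are expected to be the same as those of the
conformal theory. For integrable models this can be tested by the form factor
bootstrap \cite{S}. Nakayashiki \cite{N} and Jimbo, Miwa, Mukhin and Takeyama
\cite{JMMT} studied the polynomials which parametrize form factors of the
$SU(2)$ invariant Thirring model and the sine-Gordon model. They found that the
chiral part of this space has the character of a level one module over
$\widehat{\mathfrak{sl}}_2$. The full space was identified in \cite{FJKMMT}.

These theorems count solutions of functional equations. To make them statements
about operators, one needs a massive quantum field theory in which the chiral
algebra survives as a space of local fields. Let us review three approaches to
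the existence of such a theory.

The first is to sum the form factor series. Convergence of the two-point
function was proved for the sinh-Gordon model in \cite{K}. For the sine-Gordon
model it is posed as a problem in \cite{KS}. The second is Lechner's
construction of local algebras from an S-matrix \cite{L}. It requires that there
be no bound states; see \cite{CT} for the difficulties they cause. In
particular it does not apply to the sine-Gordon model with $\beta^2<4\pi$, where
breathers are present. The third is the Euclidean approach, which for the
sine-Gordon model goes back to \cite{F}; see \cite{GP} for recent work. In the
absence of a bare mass term, the results on the mass gap that we know of concern
small $\beta$ \cite{Y} and $\beta^2=4\pi$ \cite{BW}. The Ising model in a
magnetic field has been constructed from the lattice and has a gap \cite{CJN}.
We know of no construction for general minimal models or WZW models.

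In this paper we use the expected correspondence as a method of construction.
We take the vacuum module $V$ of the chiral algebra as the space of states, and
think of it as living on a light ray. The translation $P$ along the ray and the
Lorentz boosts then come from the Virasoro algebra. Only the generator $Q$ of
the other lightlike translation has to be found. Light-front quantization
proposes a formula for it. For the sine-Gordon model the formula is
\cite{Gr,Bu}
\begin{equation}\label{intro}
Q=\frac{2m_0^2}{\beta^2}\int_{\R}\bigl(1-\no{\cos\beta\varphi(x)}\bigr)\,dx ,
\end{equation}
where $\varphi$ is a free chiral boson. For general perturbations see
\cite{FKKVW}. The right hand side is only a quadratic form, and its integrand is
not bounded below.

We prove that this prescription defines a local field theory. We assume that $V$
is embedded in free fermions, and that the perturbing field occurs in one of the
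fermions with weight $0<h<1/2$. The main result is Theorem \ref{thm:main}. It
gives a Poincar\'e covariant net of local algebras with cyclic vacuum, a Wightman
field for each quasi-primary element of $V$, and an explicit mass gap. No
smallness of a parameter and no integrability is used. In the case
\eqref{intro}, the bottom $M_1$ of the mass spectrum satisfies
\begin{equation}\label{intro2}
\frac{8\pi-2\beta^2}{8\pi-\beta^2}\,m_0^2\le M_1^2<m_0^2
\qquad(0<\beta^2<4\pi).
\end{equation}

Let us explain the idea. The form $Q$ is the density of fermions at momentum
zero. On the whole Fock space such a form is not closable. On $V$, however, the
momentum distribution is a fractional integral of a positive measure, because
the commutant of $V$ carries away a random share of the momentum with a fixed
law. This yields closability and the gap. It also exhibits $Q$ as a monotone
limit of free fermion Hamiltonians restricted to $V$. For those, causality is a
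matter of analyticity in the upper half plane, and it passes to the limit in the
guise of complete positivity.

Several tools are borrowed. The passage from a wedge algebra to a net is due to
Borchers \cite{Bo}. Endomorphisms given by inner functions are due to Longo and
Witten \cite{LW}, and they were used to build two-dimensional models in
\cite{T,BT}. For general criteria for lightlike translations see \cite{D}.
Controlling primary fields by an embedding in free fermions is Wassermann's
idea \cite{W}.

Some limitations should be stated. Our models are defined by their light-front
Hamiltonians, and we do not prove that they coincide with the Euclidean
constructions where those exist. We do not compute S-matrices or prove
asymptotic completeness. The condition $h<1/2$ is needed in our argument, so the
repulsive sine-Gordon model and the $SU(2)$ invariant Thirring model are not
covered.

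The text is arranged as follows. Section \ref{sec:states} fixes the notation and
establishes the property of the momentum distribution. In Section
\ref{sec:action} we construct $Q$, prove the main theorem and list examples.
Section \ref{sec:SG} treats the sine-Gordon model. Two proofs are deferred to
Appendices \ref{app:core} and \ref{app:IM}.

\section{The chiral space of states}\label{sec:states}

\subsection{Free fermions}

Let $F$ be the vertex superalgebra of $n\ge3$ real fermions
$Y(\psi_j,z)=\sum_{r\in\Z+1/2}\psi_{j,r}z^{-r-1/2}$, where
$[\psi_{j,r},\psi_{l,s}]_+=\delta_{jl}\delta_{r+s,0}$ and
$\psi_{j,r}^*=\psi_{j,-r}$. Denote by $\Omega$ the vacuum, by $L_m$ the Virasoro
operators, and by $\Fc$ the Hilbert space completion. Inner products are linear
in the second argument.

We pass to the real line by $z=(x-i)/(x+i)$. Let
$\ell_m(k)=\sqrt2e^{-k}\mathsf L_m(2k)$ be the orthonormal basis of $L^2(\R_+)$
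given by the Laguerre polynomials. The annihilation operator of momentum
$k\ge 0$ is
\begin{equation}\label{ak}
a_j(k)=-i\sum_{m\ge0}\ell_m(k)\psi_{j,m+1/2},
\end{equation}
and the field on the line is
\begin{equation}\label{psix}
\psi_j(x)=\frac1{\sqrt{2\pi}}\int_0^\infty
\bigl(e^{ikx}a_j^*(k)+e^{-ikx}a_j(k)\bigr)dk
=-\frac{Y(\psi_j,z)}{\sqrt\pi\,(x+i)} .
\end{equation}
For $\xi\in F$, the vector $a_j(k)\xi$ is $e^{-k}$ times a polynomial in $k$,
and $\psi_j(x)\xi$ converges in norm for $0<\operatorname{Im}x<1$. We write
\[
a_j(g)=\int_0^\infty g(k)a_j(k)dk,\qquad
d\Gamma_j(w)=\int_0^\infty w(k)a_j^*(k)a_j(k)dk .
\]
Recall that $\|a_j(g)\|=\|g\|_{L^2}$.

The generator of translations is
\[
P=\sum_jP_j=L_0-\tfrac12(L_1+L_{-1}),\qquad P_j=d\Gamma_j(k).
\]
Its kernel is $\C\Omega$. Let $E_\Lambda$ be its spectral projection for
$[0,\Lambda]$. The dilations $D(\delta)$, $\delta>0$, satisfy
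$D(\delta)PD(\delta)^{-1}=\delta P$. The momentum distribution of a vector
$\xi\in\dom P^{1/2}$ is
\[
n_j(k;\xi)=\|a_j(k)\xi\|^2 .
\]
It is defined for almost all $k$, and
$\int k\,n_j(k;\xi)dk=\|P_j^{1/2}\xi\|^2$.

\subsection{Subalgebras}\label{subsec:sub}

Let $V\neq\C\Omega$ be a unitary vertex subalgebra of the even part of $F$. Let
$\Hc$ be its closure and $e$ the orthogonal projection onto $\Hc$. The even part
of $F$ is the level one vacuum module of $\widehat{\mathfrak{so}}_n$, which is
strongly local in the sense of \cite{CKLW}. We use the following facts from
\cite[Chapters 5--8]{CKLW}.

\begin{enumerate}
\item[(V1)] We have $L_m=L^V_m+L^c_m$, a sum of two commuting unitary
representations of the Virasoro algebra. The first is given by the conformal
vector of $V$; denote its central charge by $c$. The second commutes with all
fields of $V$. The projection $e$ commutes with $L_0$ and $L_{\pm1}$.
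\item[(V2)] For even $v\in F$ we have $eY(v,z)e=Y(ev,z)e$.
\item[(V3)] The quasi-primary fields of $V$, smeared in intervals $I\subset\R$,
generate a local M\"obius covariant net of von Neumann algebras $\Ac_V(I)$. It is
a subnet of the even fermion net. The vacuum is cyclic in $\Hc$ and separating
for each $\Ac_V(I)$.
\end{enumerate}

Set $\Mc=\Ac_V(\R_+)$, and let $\Mc_F$ be the even fermion algebra of $\R_+$,
acting on the even part of $\Fc$. The modular group of $\Mc_F$ consists of
dilations and preserves $\Mc$. Hence, by Takesaki's theorem, there is a
conditional expectation $\mathsf E:\Mc_F\to\Mc$ with
$\mathsf E(b)\Omega=eb\Omega$.

On the span of the $\psi_j$, the operator $L_0^V$ is real and symmetric. After an
orthogonal change of basis we may assume that
\[
L_0^V\psi_j=h_j\psi_j,\qquad 0\le h_j\le\tfrac12 .
\]
We set $\gamma_j=1-2h_j$. Then $L^c_0\psi_j=\frac12\gamma_j\psi_j$ and
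$L_1^c\psi_j=0$. If $h_j=0$, then $\psi_j$ commutes with $V$ and $a_j(k)V=0$.

\subsection{The momentum distribution}

In this subsection we fix $j$ with $0<h_j<1/2$ and drop it from the notation.
Thus $0<\gamma<1$.

\begin{lem}\label{lem:kernel}
For $\xi\in V$, the kernel
$\bigl(-i(x-\bar y)\bigr)^{\gamma}\ip{\psi(y)\xi}{\psi(x)\xi}$
is positive semidefinite on the strip
$0<\operatorname{Im}x,\operatorname{Im}y<1$.
\end{lem}

\begin{proof}
By the skew symmetry of vertex algebras,
\[
Y(\psi,z)\xi=e^{zL^c_{-1}}\zeta(z),\qquad
\zeta(z)=e^{zL^V_{-1}}Y(\xi,-z)\psi .
\]
By (V1), the coefficients of $\zeta(z)$ are killed by $L_1^c$ and have
$L_0^c$-eigenvalue $\gamma/2$. For two such vectors,
\[
\ip{(L^c_{-1})^l\zeta'}{(L^c_{-1})^m\zeta}
=\delta_{lm}\,m!\,\gamma(\gamma+1)\cdots(\gamma+m-1)\ip{\zeta'}{\zeta}.
\]
In particular $\zeta(z)$ is an orthogonal projection of $Y(\psi,z)\xi$, and it
converges for $0<|z|<1$. Summing the binomial series, we get
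\begin{equation}\label{factor}
\ip{Y(\psi,w)\xi}{Y(\psi,z)\xi}=(1-\bar wz)^{-\gamma}\ip{\zeta(w)}{\zeta(z)} .
\end{equation}
If $z,w$ correspond to $x,y$, then
$1-\bar wz=-2i(x-\bar y)/\bigl((x+i)\overline{(y+i)}\bigr)$. The assertion now
follows from \eqref{psix}.
\end{proof}

\begin{prop}\label{prop:frac}
For each $\xi\in\Hc\cap\dom P^{1/2}$ there is a positive measure $\nu$ on
$(0,\infty)$ such that
\begin{equation}\label{frac}
n(k;\xi)=\int_{(k,\infty)}\Bigl(1-\frac kK\Bigr)^{\gamma-1}\nu(dK)
\end{equation}
for almost all $k$. If $\xi\in E_\Lambda\Hc$, then $\nu$ is supported in
$(0,\Lambda]$.
\end{prop}

\begin{proof}
First let $\xi\in V$. Take $g\in C_c^\infty(\R_+)$ and set
$f(x)=\int g(k)e^{ikx}dk$. By \eqref{psix}, we have for $p\ge0$
\begin{equation}\label{smear}
\int_{\R+i/2}e^{ipx}f(x)\psi(x)\xi\,dx=\sqrt{2\pi}\,a\bigl(g(\cdot-p)\bigr)\xi .
\end{equation}
Integrate the kernel of Lemma \ref{lem:kernel} against $\overline{f(y)}f(x)$
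over $(\R+i/2)^2$, and insert
\begin{equation}\label{power}
u^\gamma=\frac{\gamma}{\Gamma(1-\gamma)}\int_0^\infty(1-e^{-pu})\frac{dp}{p^{1+\gamma}}
\qquad(\operatorname{Re}u>0)
\end{equation}
with $u=-i(x-\bar y)$. Fubini's theorem applies, since $f$ decreases rapidly and
$\psi(x)\xi$ is bounded on the contour. Using \eqref{smear} we obtain
\[
\int_0^\infty\Bigl(\|a(g)\xi\|^2-\|a(g(\cdot-p))\xi\|^2\Bigr)
\frac{dp}{p^{1+\gamma}}\ge0 .
\]
Let $g\ge0$ tend to the delta function at $K$. The vector $a(k)\xi$ and its
derivative in $k$ are bounded, so dominated convergence gives
\[
\mu(K):=\frac{\gamma}{\Gamma(1-\gamma)}\int_0^\infty
\bigl(n(K;\xi)-n(K+p;\xi)\bigr)\frac{dp}{p^{1+\gamma}}\ \ge\ 0 .
\]
This relation is inverted by
$n(k;\xi)=\Gamma(\gamma)^{-1}\int_k^\infty(K-k)^{\gamma-1}\mu(K)dK$. Indeed, for
the function $e^{-uk}$ in place of $n$ this follows from \eqref{power}, and we
reach $n(k;\xi)$ by differentiating in $u$ and taking linear combinations. Thus
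\eqref{frac} holds with $\nu(dK)=K^{\gamma-1}\mu(K)dK/\Gamma(\gamma)$.

Formula \eqref{frac} says that the finite measure $\tau=k\,n(k;\xi)dk$ is the
multiplicative convolution of $\rho=K^2\nu(dK)$ with the measure
$\varpi=y(1-y)^{\gamma-1}dy$ on $(0,1)$. For general $\xi$, choose $\xi_l\in V$
converging to $\xi$ in the graph norm of $P^{1/2}$. This is possible because $V$
consists of analytic vectors for $P$. Then $\tau_l\to\tau$ in total variation.
The masses of the $\rho_l$ are bounded, and
\[
\varpi\bigl((\tfrac12,1)\bigr)\,\rho_l\bigl((0,R^{-1})\cup(R,\infty)\bigr)
\le\tau_l\bigl((0,R^{-1})\cup(R/2,\infty)\bigr).
\]
So the $\rho_l$ are tight on $(0,\infty)$, and any weak limit point gives
\eqref{frac}. Finally, if $\xi\in E_\Lambda\Hc$, then $n(k;\xi)=0$ for
$k>\Lambda$, which forces $\nu((\Lambda,\infty))=0$.
\end{proof}

Integrating \eqref{frac}, we find for all $\sigma>0$
\begin{equation}\label{mellin}
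\int_0^\infty k^{\sigma-1}n(k;\xi)dk=B(\sigma,\gamma)\int K^\sigma\nu(dK),
\end{equation}
where $B$ is the beta function.

\section{Action of the Poincar\'e group on $\Hc$}\label{sec:action}

\subsection{The Hamiltonian}

Fix numbers $\lambda_j\ge0$ such that $\lambda_j=0$ unless $0<h_j<1/2$. Sums
containing $\lambda_j$ are taken over the $j$ with $\lambda_j>0$. Define a
quadratic form on $V$ by
\begin{equation}\label{defQ}
Q[\xi]=\sum_j\lambda_j\|a_j(0)\xi\|^2
=2\sum_j\lambda_j\Bigl\|\sum_{r>0}\psi_{j,r}\xi\Bigr\|^2 .
\end{equation}
We write $Q[\xi,\eta]$ for its polarization.

Let us first see that \eqref{defQ} is the light-front Hamiltonian. Set
\[
\Phi_j(x)=\lim_{y\to\infty}2\pi i(y-x)\,\psi_j(y)\psi_j(x),
\]
as a sesquilinear form on $V$. By \eqref{factor}, the commutant of $V$
contributes to $\psi_j(y)\psi_j(x)$ only the factor $(y-x)^{-\gamma_j}$. So
$\Phi_j(x)$ is the chiral vertex operator of weight $h_j$ for $V$, with its
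conjugate placed at infinity and with vacuum expectation value $1$.

\begin{lem}\label{lem:LF}
For $\xi\in V$ we have
\[
Q[\xi]=\sum_j\frac{\lambda_j}{2\pi}\int_\R\ip{\xi}{(1-\Phi_j(x))\xi}\,dx .
\]
\end{lem}

\begin{proof}
Write $a=a_j(0)$. Inside normal ordered products, \eqref{psix} gives
\[
\psi_j(y)=\frac{i(a^*-a)}{\sqrt{2\pi}\,y}+O(y^{-2}),\qquad
\lim_{R\to\infty}\int_{-R}^R\psi_j(x)dx=\sqrt{\pi/2}\,(a^*+a).
\]
Hence $1-\Phi_j(x)=\sqrt{2\pi}\,\no{(a^*-a)\psi_j(x)}$. This is $O(x^{-2})$
because $\no{(a^*-a)^2}=0$. Its integral is
$\pi\,\no{(a^*-a)(a^*+a)}=2\pi a^*a$.
\end{proof}

For $\sigma>0$, consider the free Hamiltonian
\[
H_\sigma=\sum_j\frac{\lambda_j}{B(\sigma,\gamma_j)}\,d\Gamma_j(k^{\sigma-1})
\]
on $\Fc$. The restriction of its quadratic form to $\Hc$ is closed, and its
domain contains $V$. Let $Q_\sigma$ be the associated self-adjoint operator on
$\Hc$, and $Q_\sigma[\cdot]$ the form. Since $e$ commutes with translations and
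dilations, $Q_\sigma$ commutes with $P$ and
$D(\delta)Q_\sigma D(\delta)^{-1}=\delta^{\sigma-1}Q_\sigma$.

For $\xi\in E_\Lambda\Hc$ let $\nu_\xi=\sum_j\lambda_j\nu_j$, where the $\nu_j$
are given by Proposition \ref{prop:frac}. By \eqref{mellin},
\begin{equation}\label{moments}
Q_\sigma[\xi]=\int_{(0,\Lambda]}K^\sigma\nu_\xi(dK).
\end{equation}

\begin{prop}\label{prop:Q}
The form \eqref{defQ} is closable. Let $Q\ge0$ be the self-adjoint operator
associated with its closure. Then
\begin{enumerate}
\item $Q_\sigma\to Q$ in the strong resolvent sense as $\sigma\downarrow0$;
\item $Q\Omega=0$, $Q$ commutes with $P$, and
$D(\delta)QD(\delta)^{-1}=\delta^{-1}Q$;
\item $Q[\xi]=\nu_\xi((0,\Lambda])$ for $\xi\in E_\Lambda\Hc$, where both sides
may be infinite.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{moments}, the closed forms $\Lambda^{-\sigma}Q_\sigma$ on
$E_\Lambda\Hc$ increase as $\sigma\downarrow0$. Their limit is the form
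$\widetilde Q[\xi]=\nu_\xi((0,\Lambda])$, which is therefore closed.

For $\xi\in V$ we have $Q_\sigma[\xi]\to Q[\xi]$, since
$\sigma B(\sigma,\gamma_j)\to1$ and $n_j(k;\xi)$ is smooth at $k=0$. As
$Q_\sigma[E_\Lambda\xi]\le Q_\sigma[\xi]$, the form $\widetilde Q$ is finite on
the dense subspace $E_\Lambda V$. By the monotone convergence theorem for forms
\cite{Si}, $Q_\sigma$ converges on $E_\Lambda\Hc$ in the strong resolvent sense.
This holds for every $\Lambda$. Hence $Q_\sigma$ converges on $\Hc$ to a
self-adjoint operator $\widetilde Q\ge0$, and (1)--(3) hold for $\widetilde Q$.

For $\xi\in V$ we have $P\xi\in V$ and
\[
0\le Q_\sigma[\xi]-Q_\sigma[E_\Lambda\xi]\le\Lambda^{-2}Q_\sigma[P\xi].
\]
Letting $\sigma\to0$ and then $\Lambda\to\infty$, we get
$\widetilde Q[\xi]=Q[\xi]$. So \eqref{defQ} is closable. In Appendix
\ref{app:core} we show that $V$ is a form core for $\widetilde Q$. Therefore
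$\widetilde Q=Q$.
\end{proof}

\subsection{Causality}

Let $\Nc$ be a von Neumann algebra with cyclic and separating vector $\Omega$.
Denote by $\Cc(\Nc)$ the set of contractions $X$ for which there is a unital
completely positive map $\alpha:\Nc\to\Nc$ with
\[
Xb\Omega=\alpha(b)\Omega\qquad(b\in\Nc).
\]

\begin{lem}\label{lem:CP}
The set $\Cc(\Nc)$ is closed under products and weak limits. If
$X\in\Cc(\Nc)$ is unitary, then $X\Nc X^{-1}\subset\Nc$.
\end{lem}

\begin{proof}
The claim on products is clear. Suppose $X_l\to X$ weakly. The operators
$\alpha_l(b)$ are bounded by $\|b\|$, and
$\alpha_l(b)b'\Omega=b'X_lb\Omega$ converges weakly for $b'\in\Nc'$. So
$\alpha_l(b)$ has a weak limit $\alpha(b)\in\Nc$, and $\alpha$ is unital and
completely positive.

Let $X$ be unitary. Then $X^*\Omega=\Omega$, so
\[
\ip\Omega{\alpha(b^*b)\Omega}=\|b\Omega\|^2=\|\alpha(b)\Omega\|^2 .
\]
By the Schwarz inequality $\alpha(b^*b)-\alpha(b)^*\alpha(b)\ge0$, and this
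operator must vanish because $\Omega$ is separating. Thus $\alpha$ is a
homomorphism. Consequently $Xb=\alpha(b)X$ on the dense set $\Nc\Omega$.
\end{proof}

Call a function $\phi$ on the upper half plane \emph{admissible} if it is
holomorphic, $|\phi|\le1$ and $\phi(-\bar k)=\overline{\phi(k)}$. For admissible
$\phi_1,\dots,\phi_n$, let $\Gamma(\phi)$ be the second quantization of the
contraction which multiplies the wave function of the $j$-th fermion by
$\phi_j(k)$, $k>0$.

\begin{lem}\label{lem:LW}
We have $\Gamma(\phi)\in\Cc(\Mc_F)$.
\end{lem}

\begin{proof}
Suppose first that the $\phi_j$ are inner, as in \cite{LW}. Then $\Gamma(\phi)$
is unitary and fixes $\Omega$. It conjugates the smeared field $\psi_j(f)$ into
$\psi_j(f')$, where the transform $\int f'(x)e^{ikx}dx$ is $\phi_j(k)$ times that
of $f$. By the Paley--Wiener theorem, $f'$ is supported in $\R_+$ if $f$ is.
Hence $\Gamma(\phi)\Mc_F\Gamma(\phi)^{-1}\subset\Mc_F$.

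By Carath\'eodory's theorem \cite[Theorem I.2.1]{Ga}, an admissible function is a
locally uniform limit of finite Blaschke products. These can be taken
admissible: after a Cayley transform the function has real Taylor coefficients,
and the Schur algorithm preserves this property. The boundary values converge in
the weak-$*$ topology of $L^\infty$. So the second quantizations converge weakly,
and Lemma \ref{lem:CP} applies.
\end{proof}

\begin{prop}\label{prop:causal}
For $t\ge0$ we have $e^{-itQ}\Mc e^{itQ}\subset\Mc$.
\end{prop}

\begin{proof}
Let $0<\sigma<1$ and $z_\sigma=te^{i\pi(1-\sigma)/2}$. For $C\ge0$ the function
$\exp(-C(-ik)^{\sigma-1})$ is admissible, and
$(-ik)^{\sigma-1}=e^{i\pi(1-\sigma)/2}k^{\sigma-1}$ for $k>0$. By Lemma
\ref{lem:LW}, $e^{-z_\sigma H_\sigma/N}\in\Cc(\Mc_F)$ for all $N\ge1$. Composing
the corresponding map $\alpha$ with $\mathsf E$, we see that the operator
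$e\,e^{-z_\sigma H_\sigma/N}e$ on $\Hc$ belongs to $\Cc(\Mc)$.

Kato's product formula \cite{Ka}, in the case where one of the two semigroups is
a projection, states that
\[
\bigl(e\,e^{-zH_\sigma/N}e\bigr)^N\longrightarrow e^{-zQ_\sigma}
\qquad(N\to\infty)
\]
strongly on $\Hc$ for $z>0$. Here $Q_\sigma$ appears as the operator of the
restricted form. The left hand side is holomorphic and bounded by $1$ for
$\operatorname{Re}z>0$, so by Vitali's theorem the convergence holds there too.
Hence $e^{-z_\sigma Q_\sigma}\in\Cc(\Mc)$.

As $\sigma\downarrow0$, the functions $e^{-z_\sigma u}$ converge to $e^{-itu}$,
boundedly and locally uniformly in $u\ge0$. By Proposition \ref{prop:Q}(1),
$e^{-z_\sigma Q_\sigma}\to e^{-itQ}$ strongly. The limit is unitary, and Lemma
\ref{lem:CP} gives the assertion.
\end{proof}

\subsection{Local operators}

Let $x=(x^+,x^-)$ be light cone coordinates on Minkowski space, and let
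$W=\{x^+>0>x^-\}$ be the right wedge. Set
\[
U(x)=e^{i(x^+P+x^-Q)},\qquad \Mc_x=U(x)\Mc U(x)^{-1}.
\]
The square of the mass operator is $PQ$. Every double cone has the form
$O_{x,y}=(x+W)\cap(y-W)$ with $y-x\in W$. Following \cite{Bo}, we define
\[
\Ac(O_{x,y})=\Mc_x\cap\Mc_y' .
\]
We can now state the main theorem.

\begin{thm}\label{thm:main}
Let $V$ and $\lambda_j$ be as above.
\begin{enumerate}
\item The operators $U(x)$ and $D(\delta)$ give a unitary representation of the
Poincar\'e group on $\Hc$ with positive energy. The translation invariant
vectors are the multiples of $\Omega$.
\item The algebras $\Ac(O)$ form an isotone, local and Poincar\'e covariant net.
The vacuum is cyclic for the algebra of every double cone.
\item Each quasi-primary field $v(x^+)$ of $V$ is the restriction to $x^-=0$ of a
tempered Wightman field $v(x^+,x^-)$, whose Lorentz spin is the conformal weight
of $v$. These fields are mutually local, and $\Omega$ is cyclic for them.
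\item We have $PQ\ge m^2$ on $\Omega^\perp$ in each of the following cases.
\begin{enumerate}
\item $\lambda_j>0$ for all $j$ with $h_j>0$, and
$m^2=\min_{h_j>0}\lambda_j\gamma_j(1+\gamma_j)$.
\item The quasi-primary vectors of weight two in $V$ are the multiples of the
conformal vector, and $m^2=c^{-1}\sum_j\lambda_jh_j\gamma_j(1+\gamma_j)$.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{proof}
Assertion (1) follows from Proposition \ref{prop:Q}(2) and $\ker P=\C\Omega$.

(2) We have $\Mc_{(s,0)}=\Ac_V((s,\infty))$. Together with Proposition
\ref{prop:causal}, this shows that $\Mc_y\subset\Mc_x$ whenever
$y-x\in\overline W$. Isotony follows. If $O_{x',y'}$ is spacelike to $O_{x,y}$
and lies to its right, then $x'-y\in\overline W$. Hence
$\Ac(O_{x',y'})\subset\Mc_y\subset\Ac(O_{x,y})'$, which is locality. Covariance
holds because dilations preserve $\Mc$. Finally, for $y\in W$ we have
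$\Mc_y\subset\Mc_{(y^+,0)}$, so that
\[
\Ac(O_{0,y})\supset\Ac_V\bigl((0,y^+)\bigr).
\]
Cyclicity now follows from (V3) and translation covariance.

(3) Let $v$ have weight $\ell$. The field $v(x^+)$ is a Wick polynomial in the
fermions and their derivatives. The part of $\partial^m\psi_j$ with momenta at
most $\Lambda$ has norm $O(\Lambda^{m+1/2})$, so
$\|E_\Lambda v(x^+)E_\Lambda\|\le C\Lambda^\ell$. Split a Schwartz function $f$
into pieces whose Fourier transforms are supported in the intervals
$[l-1,l+1]$, $l\in\Z$. The $l$-th piece changes $P$ by at most $|l|+1$, and its
$L^1$ norm decreases rapidly in $l$. It follows that for each $r\ge0$ the norm of
\[
(1+P)^r\,v(f)\,(1+P)^{-r-\ell-1}
\]
is bounded by a Schwartz seminorm of $f$. For $G\in\mathcal S(\R^2)$ set
\[
v(G)=\int_\R e^{itQ}\,v\bigl(G(\cdot,t)\bigr)\,e^{-itQ}\,dt .
\]
As $Q$ commutes with $P$, the same bounds hold for $v(G)$. This field is
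covariant under $U$ and $D$. Its commutators with $P$ and $Q$ are therefore given
by derivatives of $G$, and it preserves the smooth vectors of $P+Q$.

If $G$ has compact support in $W$, the closure of each integrand is affiliated
with $\Mc$ by Proposition \ref{prop:causal}. If the support is in $-W$, it is
affiliated with $\Mc'$. Two such integrands commute on the smooth vectors of $P$.
Translations and a partition of unity give locality. When $G$ tends to
$f(x^+)\delta(x^-)$, the operator $v(G)$ tends to $v(f)$ in the topology of the
smooth vectors of $P$. This proves the claims on restriction and cyclicity.

(4) Since $B(2,\gamma)^{-1}=\gamma(1+\gamma)$, we have
\begin{equation}\label{Q2}
Q_2[\xi]=\sum_j\lambda_j\gamma_j(1+\gamma_j)\ip\xi{P_j\xi}.
\end{equation}
In case (a) this is at least $m^2\ip\xi{P\xi}$, because $P_j$ vanishes on $\Hc$
when $h_j=0$. In case (b), the conformal vector of the $j$-th fermion is
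quasi-primary. Its inner product with the conformal vector of $V$ is $h_j/2$,
while the latter has squared norm $c/2$. By (V2),
\begin{equation}\label{ePe}
eP_je=(h_j/c)\,Pe ,
\end{equation}
so \eqref{Q2} equals $m^2\ip\xi{P\xi}$.

On the other hand, \eqref{moments} and Proposition \ref{prop:Q}(3) give
$Q_2[\xi]\le\Lambda^2Q[\xi]$ on $E_\Lambda\Hc$. Hence $PQ\ge m^2P^2/\Lambda^2$
there. Decomposing the spectrum of $P$ into intervals
$((1-\epsilon)\Lambda,\Lambda]$, we get $PQ\ge(1-\epsilon)^2m^2$ on
$\Omega^\perp$ for every $\epsilon>0$.
\end{proof}

\noindent{\it Remark.}\quad
Taking $x^+$-derivatives of the fields in (3), we obtain an embedding of $V$ into
the space of local fields of the massive theory, under which conformal weight
becomes Lorentz spin. This is the operator counterpart of the character formulas
recalled in the Introduction. Rescaling $x\mapsto\delta x$ amounts to replacing
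$Q$ by $\delta^2Q$. So at short distances the rescaled correlation functions of
these fields tend to those of the chiral conformal theory.

\subsection{Examples}
\

\smallskip
\noindent{\bf WZW models}.\quad
Let $V$ be the level $k$ vacuum module of $\widehat{\mathfrak{sl}}_N$, realized
by $Nk$ complex fermions. All weights are equal to
\[
h=\frac{N^2-1}{2N(N+k)}<\frac12 .
\]
With equal $\lambda_j>0$, the perturbing field is
$\mathrm{tr}\,g+\mathrm{tr}\,g^{-1}$, and case (a) gives a gap. For $N=2$ and
$k=1$, the space $V$ is the basic module of $\widehat{\mathfrak{sl}}_2$. It
carries here the relevant perturbation with $h=1/4$, rather than the marginal one
considered in \cite{JMMT}.

\medskip
\noindent{\bf Minimal models}.\quad
Let $V$ be the Virasoro vacuum module with $c=1-6/(p(p+1))$, $p\ge3$. It is the
coset of the diagonal $\widehat{\mathfrak{sl}}_2$ in the product of levels $p-2$
and $1$ \cite{GKO}, which we realize by $4(p-2)+4$ real fermions. The two groups
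of fermions have the weights
\[
\frac3{4p}-\frac3{4(p+1)}=h_{2,2},\qquad
\frac14-\frac3{4(p+1)}=h_{1,2}.
\]
Both lie in $(0,1/2)$, and case (b) applies. We obtain massive theories for the
perturbations by $\Phi_{1,2}$, by $\Phi_{2,2}$, and by their positive
combinations. For $p=3$ both weights are $1/16$, and the theory is the Ising
model in a magnetic field.

\section{The sine-Gordon model}\label{sec:SG}

\subsection{The field equation}

Take $n=4$. Bosonize the pairs $(\psi_1,\psi_2)$ and $(\psi_3,\psi_4)$ by chiral
bosons $\varphi^{(1)}$ and $\varphi^{(2)}$. Given $0<\beta^2<4\pi$, write
$\beta=\sqrt{4\pi}\cos\vartheta$ and set
\[
\varphi(x)=\cos\vartheta\,\varphi^{(1)}(x)+\sin\vartheta\,\varphi^{(2)}(x)
=\int_0^\infty\bigl(e^{ikx}b^*(k)+e^{-ikx}b(k)\bigr)\frac{dk}{\sqrt{4\pi k}} ,
\]
where $[b(k),b^*(k')]=\delta(k-k')$. Let $V$ be generated by
$J=\partial\varphi$. Then $\Hc$ is the Fock space of the $b(k)$, and
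\[
c=1,\qquad h_1=h_2=\frac{\beta^2}{8\pi},\qquad
\gamma:=\gamma_1=\gamma_2=\sin^2\vartheta=1-\frac{\beta^2}{4\pi}.
\]
For $m_0>0$ we choose
\[
\lambda_1=\lambda_2=\lambda=\frac{2\pi m_0^2}{\beta^2}=\frac{m_0^2}{2(1-\gamma)},
\qquad\lambda_3=\lambda_4=0 .
\]
On neutral states the boson-fermion correspondence reads
\[
2\pi i(y-x)\sum_{j=1,2}\psi_j(y)\psi_j(x)
=2\,\no{\cos\sqrt{4\pi}\bigl(\varphi^{(1)}(x)-\varphi^{(1)}(y)\bigr)} .
\]
Between vectors of $V$ we may replace $\sqrt{4\pi}\varphi^{(1)}$ by
$\beta\varphi$, and the terms containing $\varphi(y)$ vanish as $y\to\infty$.
Thus $\Phi_1+\Phi_2=2\,\no{\cos\beta\varphi}$. By Lemma \ref{lem:LF}, $Q$ is
exactly the Hamiltonian \eqref{intro}. From
$[\varphi(x),J(y)]=\frac i2\delta(x-y)$ we get, in the sense of forms on $V$,
\[
\partial_-\partial_+\varphi=i[Q,J]=-\frac{m_0^2}{\beta}\,\no{\sin\beta\varphi}.
\]
Theorem \ref{thm:main} applies, with case (b) of (4).

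\subsection{The lightest particle}

Let $\Kc_\ell$ be the space of quasi-primary vectors of weight $\ell$.
Decomposition under the M\"obius group gives
\begin{equation}\label{decomp}
\Omega^\perp=L^2(\R_+,dp)\otimes\Kc,\qquad\Kc=\bigoplus_{\ell\ge1}\Kc_\ell .
\end{equation}
Here $P$ is multiplication by $p$, and dilations act on the first factor. The
vectors of weight at most $d$ in $L^2(\R_+)\otimes\Kc_\ell$ are spanned by
$p^{r-1/2}e^{-p}\otimes v$ with $\ell\le r\le d$ and $v\in\Kc_\ell$.

Translations and dilations act irreducibly on $L^2(\R_+)$. Hence
$Q=p^{-1}\otimes\mass^2$ for a positive operator $\mass^2$ on $\Kc$. The boson
number $N_b$ also acts on $\Kc$, and its eigenspace $N_b=1$ is the line $\Kc_1$.
Let $M_1^2$ be the bottom of the spectrum of $\mass^2$.

\begin{thm}\label{thm:SG}
Let $0<\beta^2<4\pi$.
\begin{enumerate}
\item The bounds \eqref{intro2} hold, and the truncated four-point function of
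the Wightman field $J$ is not zero.
\item If $\beta^2<2\pi(3-\sqrt3)$, then $M_1^2$ is a simple eigenvalue of
$\mass^2$. The rest of the spectrum lies in $[2\gamma(1+\gamma)m_0^2,\infty)$,
and $2\gamma(1+\gamma)>1$. The field $J$ connects this one-particle mass shell
with the vacuum.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\xi\in E_\Lambda\Hc$ be a unit vector with $N_b\ge r$. By \eqref{moments}
and the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
Q_1[\xi]^2\le Q[\xi]\,Q_2[\xi].
\end{equation}
By \eqref{Q2} and \eqref{ePe},
$Q_2[\xi]=\lambda\gamma(1-\gamma^2)\ip\xi{P\xi}$.

Next, $Q_1[\xi]$ is $\lambda\gamma$ times the expectation of
$N_{12}=d\Gamma_1(1)+d\Gamma_2(1)$. On neutral states $N_{12}$ is even. So
$N_{12}\ge2(1-\Pi)$, where $\Pi$ projects onto the states without fermions of the
first two kinds. Among neutral states, these are the states without bosons
$\varphi^{(1)}$. Therefore
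$e\Pi e=(\sin^2\vartheta)^{N_b}=\gamma^{N_b}$, and
$Q_1[\xi]\ge2\lambda\gamma(1-\gamma^r)$.

Apply \eqref{CS} to $\xi=f\otimes v$ with $f$ concentrated near $p=1$. We find
that on the subspace $N_b\ge r$ of $\Kc$ the form of $\mass^2$ is at least
\begin{equation}\label{lower}
\frac{2\gamma}{1+\gamma}\Bigl(\frac{1-\gamma^r}{1-\gamma}\Bigr)^2m_0^2 .
\end{equation}
The case $r=1$ is the lower bound in \eqref{intro2}.

The quadratic term of \eqref{intro} shows that the form of $\mass^2$ takes the
value $m_0^2$ on a unit vector of $\Kc_1$. The quartic term gives a matrix element
of $Q$ between one and three bosons. Its kernel is a nonzero multiple of
$\delta(p-k_1-k_2-k_3)(pk_1k_2k_3)^{-1/2}$. So $\Kc_1$ is not an eigenspace, and
$M_1<m_0$. For the same reason, the function
\[
t\mapsto\ip{\no{J(f_1)J(f_2)J(f_3)}\Omega}{e^{itQ}J(f_4)\Omega}
\]
has nonzero derivative at $t=0$ for suitable $f_l$. It is a truncated four-point
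function of $J$. This proves (1).

For $r=2$ the bound \eqref{lower} is $2\gamma(1+\gamma)m_0^2$. It exceeds $m_0^2$
exactly when $\gamma>(\sqrt3-1)/2$, that is, when $\beta^2<2\pi(3-\sqrt3)$. It
holds on the orthogonal complement of the line $\Kc_1$. By the min-max principle,
the spectral subspace below this bound has dimension at most one. It is nonzero
by (1), and it cannot be orthogonal to $\Kc_1$. This proves (2).
\end{proof}

In the range of (2), the Haag--Ruelle theory therefore provides scattering states
for this particle, which is the first breather.

\medskip
\noindent{\it Remark.}\quad
Let us compare \eqref{intro2} with the conjectured exact solution. Set
$\varrho=\beta^2/(8\pi-\beta^2)$, so that our bounds read
$1-\varrho\le M_1^2/m_0^2<1$. According to \cite{Bu}, $-m_0^2/\beta^2$ should be
the vacuum expectation value of the potential. With the soliton mass $M$, the
predicted vacuum energy is $-\frac14M^2\tan(\pi\varrho/2)$ \cite{DV}, and
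$M_1=2M\sin(\pi\varrho/2)$. These formulas give
\[
M_1^2/m_0^2=\frac{\sin\pi\varrho}{\pi\varrho}.
\]
This value lies between our bounds. It is asymptotic to both of them as
$\beta\to0$, and to the lower one as $\beta^2\to4\pi$.

\subsection{Integrals of motion}

Let $u\in V$ be a hermitian quasi-primary field of weight $s+1\ge2$. We call it a
\emph{conserved density} if, for both signs, the residue at $y=x$ of the operator
product $u(y)\,\no{e^{\pm i\beta\varphi(x)}}$ is a total derivative in $x$.
Feigin and Frenkel \cite{FF} proved that for generic $\beta$ there is a nonzero
conserved density for every odd $s$. The same then holds for all $\beta\ne0$,
since the space of solutions of these linear conditions can only grow at special
values. The charges $I_u=\int u(x)dx$ are the quantum KdV Hamiltonians.

\begin{thm}\label{thm:IM}
Let $0<\beta^2<4\pi$ and let $u$ be a conserved density. Then $I_u$ extends to a
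self-adjoint operator with $\pm I_u\le CP^s$ which commutes with all $U(x)$.
\end{thm}

For the proof, see Appendix \ref{app:IM}. Thus the theory constructed here has
the infinite family of local conservation laws from which the factorized S-matrix
of the bootstrap is derived in \cite{Z}.

\appendix

\section{The core property}\label{app:core}

We complete the proof of Proposition \ref{prop:Q}. Let $\mathcal D$ be the form
domain of $\widetilde Q$ with the form norm, and $\mathcal D_0$ the closure of
$V$ in it. We have to show that $\mathcal D_0=\mathcal D$.

For $t>0$, the generating function of the Laguerre polynomials gives
\[
g_t(k):=\sum_{m\ge0}e^{-t(m+1/2)}\ell_m(0)\ell_m(k)
=\frac{e^{-k\coth(t/2)}}{\sinh(t/2)} .
\]
By \eqref{ak}, $a_j(0)e^{-tL_0}=e^{-tL_0}a_j(g_t)$ on $F$. Hence for $\eta\in V$
\begin{equation}\label{heat}
\widetilde Q[e^{-tL_0}\eta]\le\sum_j\lambda_j\|a_j(g_t)\eta\|^2 .
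\end{equation}
The operators $a_j(g_t)$ are bounded. So $e^{-tL_0}$ maps $\Hc$ continuously into
$\mathcal D_0$, and \eqref{heat} holds for all $\eta\in\Hc$.

Now let $\eta\in\mathcal D\cap E_\Lambda\Hc$. We have
$\int g_t\,dk=1/\cosh(t/2)\le1$. The Cauchy--Schwarz inequality and \eqref{frac}
give
\[
\|a_j(g_t)\eta\|^2\le\int g_t(k)n_j(k;\eta)dk
=\int\nu_j(dK)\int_0^1Kg_t(Ky)(1-y)^{\gamma_j-1}dy .
\]
The inner integral is at most
\[
\sup_{u>0}\int_0^1ue^{-uy}(1-y)^{\gamma_j-1}dy,
\]
which is finite because $\gamma_j>0$. Therefore
$\widetilde Q[e^{-tL_0}\eta]\le C\widetilde Q[\eta]$ uniformly in $t$. As
$t\to0$, the vectors $e^{-tL_0}\eta\in\mathcal D_0$ stay bounded in $\mathcal D$
and converge to $\eta$ in $\Hc$. So they converge weakly in $\mathcal D$, and
$\eta\in\mathcal D_0$. The union of the spaces $\mathcal D\cap E_\Lambda\Hc$ is
dense in $\mathcal D$, since $\widetilde Q$ commutes with $P$. Thus
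$\mathcal D_0=\mathcal D$. \qed

\section{Proof of Theorem \ref{thm:IM}}\label{app:IM}

Write $I=I_u$. Denote by $V_{\le d}$ the span of the vectors of weight at most
$d$, and set $\Kc_{\le d}=\bigoplus_{\ell\le d}\Kc_\ell$ and
$\Kc_{\rm fin}=\bigcup_d\Kc_{\le d}$.

First we bound $I$. Let $J^-$ be the annihilation part of $J$. For every $m$, the
norm $\|\partial^mJ^-(x)E_\Lambda\|$ is finite and independent of $x$, and
\[
\int\|\partial^mJ^-(x)E_\Lambda\xi\|^2dx\le C_{m,\Lambda}\|\xi\|^2 .
\]
By momentum conservation, each Wick monomial contributing to $I$ has at least one
creation and one annihilation factor. The Cauchy--Schwarz inequality in $x$ shows
that $I$ is bounded on $E_\Lambda\Hc$. It commutes with $P$ and is homogeneous of
degree $s$ under dilations. Hence, in \eqref{decomp},
\[
I=p^s\otimes\hat I
\]
with a bounded self-adjoint operator $\hat I$. It remains to prove that $\hat I$
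commutes with $\mass^2$.

On the circle, $I$ is a multiple of $\oint(1-z)^{2s}Y(u,z)dz$. So
$IV_{\le d}\subset V_{\le d+s}$. We claim that
\begin{equation}\label{sym}
Q[I\xi,\eta]=Q[\xi,I\eta]\qquad(\xi,\eta\in V).
\end{equation}
Let $X(x)=\no{e^{\pm i\beta\varphi(x)}}$. By Wick's theorem,
$\ip\xi{u(y)X(x)\eta}$ is a rational function of $y$ with poles at $\pm i$ and
$x$, and it is $O(y^{-s-1})$ at infinity. The residues at $\pm i$ give the two
terms of $\ip{I\xi}{X(x)\eta}-\ip\xi{X(x)I\eta}$. So this difference is a
constant multiple of the residue at $y=x$. By assumption, that residue is the
$x$-derivative of a matrix element of a normal ordered field. The matrix element
is a rational function of $x$ which is bounded at infinity, so the integral over
$x$ vanishes. In view of \eqref{intro}, this proves \eqref{sym}.

Let $q$ be the quadratic form of $\mass^2$, and set $f_d=p^{d-1/2}e^{-p}$. Then
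$f_d\otimes\Kc_{\le d}\subset V_{\le d}$. Applying the preceding paragraph to
these vectors, we get
\[
\hat I\Kc_{\le d}\subset\Kc_{\le d+s},\qquad
q(\hat Iv,w)=q(v,\hat Iw)\quad(v,w\in\Kc_{\rm fin}).
\]
On $V_{\le d}$ at most $d$ modes of each fermion contribute to \eqref{defQ}, so
$Q[\xi]\le Cd^2\|\xi\|^2$ there. The expectation of $p^{-1}$ in $f_d$ is
$2/(2d-1)$. Hence $q(v)\le Cd^3\|v\|^2$ on $\Kc_{\le d}$.

For $v\in\Kc_{\le d}$ we have
$q(\hat Iv)=q(\hat I^2v,v)\le q(\hat I^2v)^{1/2}q(v)^{1/2}$. Iterating this
inequality, we obtain for $N=2^l$
\[
q(\hat Iv)\le q(\hat I^Nv)^{1/N}q(v)^{1-1/N}
\le\bigl(C(d+Ns)^3\|v\|^2\bigr)^{1/N}\|\hat I\|^2\,q(v)^{1-1/N}.
\]
Letting $N\to\infty$ gives $q(\hat Iv)\le\|\hat I\|^2q(v)$.

Since $V$ is a form core for $Q$, the space $\Kc_{\rm fin}$ is a core for $q$. To
see this, approximate $f\otimes v$ by vectors of $V$, where
$f\in C_c^\infty(\R_+)$, and take the partial inner product with $f$. Therefore
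$\hat I$ preserves the domain of $q$ and is symmetric with respect to $q$. It
follows that $\hat I$ preserves the domain of $\mass^2$ and commutes with it.
\qed

\begin{thebibliography}{FJKMMT}

\bibitem[BW]{BW} R. Bauerschmidt and C. Webb, The Coleman correspondence at the
free fermion point, J. Eur. Math. Soc. {\bf 26} (2024).

\bibitem[BT]{BT} M. Bischoff and Y. Tanimoto, Integrable QFT and Longo--Witten
endomorphisms, Ann. Henri Poincar\'e {\bf 16} (2015).

\bibitem[Bo]{Bo} H.-J. Borchers, The CPT-theorem in two-dimensional theories of
local observables, Commun. Math. Phys. {\bf 143} (1992).

\bibitem[Bu]{Bu} M. Burkardt, Light-front quantization of the sine-Gordon model,
Phys. Rev. D {\bf 47} (1993).

\bibitem[CT]{CT} D. Cadamuro and Y. Tanimoto, Wedge-local fields in integrable
models with bound states, arXiv:1502.01313.

\bibitem[CJN]{CJN} F. Camia, J. Jiang and C. M. Newman, Exponential decay for the
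near-critical scaling limit of the planar Ising model, Comm. Pure Appl. Math.
{\bf 73} (2020).

\bibitem[CKLW]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From
vertex operator algebras to conformal nets and back, Mem. Amer. Math. Soc.
{\bf 254} (2018).

\bibitem[D]{D} D. R. Davidson, Endomorphism semigroups and lightlike
translations, Lett. Math. Phys. {\bf 38} (1996).

\bibitem[DV]{DV} C. Destri and H. J. de Vega, New exact results in affine Toda
field theories: free energy and wave-function renormalizations, Nucl. Phys. B
{\bf 358} (1991).

\bibitem[FF]{FF} B. Feigin and E. Frenkel, Integrals of motion and quantum
groups, Lecture Notes in Math. {\bf 1620}, Springer, 1996.

\bibitem[FJKMMT]{FJKMMT} B. Feigin, M. Jimbo, M. Kashiwara, T. Miwa, E. Mukhin
and Y. Takeyama, A functional model for the tensor product of level $1$ highest
and level $-1$ lowest modules for the quantum affine algebra
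$U_q(\widehat{\mathfrak{sl}}_2)$, arXiv:math/0310284.

\bibitem[FKKVW]{FKKVW} A. L. Fitzpatrick, J. Kaplan, E. Katz, L. G. Vitale and
M. T. Walters, Lightcone effective Hamiltonians and RG flows, JHEP {\bf 08}
(2018) 120.

\bibitem[F]{F} J. Fr\"ohlich, Classical and quantum statistical mechanics in one
and two dimensions: two-component Yukawa and Coulomb systems, Commun. Math.
Phys. {\bf 47} (1976).

\bibitem[Ga]{Ga} J. B. Garnett, {\it Bounded analytic functions}, Academic Press,
1981.

\bibitem[GKO]{GKO} P. Goddard, A. Kent and D. Olive, Unitary representations of
the Virasoro and super-Virasoro algebras, Commun. Math. Phys. {\bf 103} (1986).

\bibitem[Gr]{Gr} P. A. Griffin, The sine-Gordon model and the small $k^+$ region
of light-cone perturbation theory, Phys. Rev. D {\bf 46} (1992).

\bibitem[GP]{GP} M. Gubinelli and P. Paulovics, Composite local observables of
sine-Gordon via stochastic analysis, arXiv:2611.14296.

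\bibitem[JMMT]{JMMT} M. Jimbo, T. Miwa, E. Mukhin and Y. Takeyama, Form factors
and action of $U_{\sqrt{-1}}(\widetilde{\mathfrak{sl}}_2)$ on $\infty$-cycles,
arXiv:math/0305323.

\bibitem[Ka]{Ka} T. Kato, Trotter's product formula for an arbitrary pair of
self-adjoint contraction semigroups, in {\it Topics in functional analysis},
Academic Press, 1978.

\bibitem[K]{K} K. K. Kozlowski, On convergence of form factor expansions in the
infinite volume quantum Sinh-Gordon model in 1+1 dimensions, arXiv:2007.01740.

\bibitem[KS]{KS} K. K. Kozlowski and A. Simon, Form factors of field exponentials
in the 1+1 dimensional Sine-Gordon model, arXiv:2608.14365.

\bibitem[L]{L} G. Lechner, Construction of quantum field theories with
factorizing S-matrices, Commun. Math. Phys. {\bf 277} (2008).

\bibitem[LW]{LW} R. Longo and E. Witten, An algebraic construction of boundary
quantum field theory, Commun. Math. Phys. {\bf 303} (2011).

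\bibitem[N]{N} A. Nakayashiki, The chiral space of local operators in
$SU(2)$-invariant Thirring model, arXiv:math/0303192.

\bibitem[Si]{Si} B. Simon, A canonical decomposition for quadratic forms with
applications to monotone convergence theorems, J. Funct. Anal. {\bf 28} (1978).

\bibitem[S]{S} F. A. Smirnov, {\it Form factors in completely integrable models
of quantum field theory}, World Scientific, 1992.

\bibitem[T]{T} Y. Tanimoto, Construction of two-dimensional quantum field models
through Longo--Witten endomorphisms, Forum Math. Sigma {\bf 2} (2014).

\bibitem[W]{W} A. Wassermann, Operator algebras and conformal field theory III,
Invent. Math. {\bf 133} (1998).

\bibitem[Y]{Y} W.-S. Yang, Debye screening for two-dimensional Coulomb systems at
high temperatures, J. Stat. Phys. {\bf 49} (1987).

\bibitem[Z]{Z} A. B. Zamolodchikov, Integrable field theory from conformal field
theory, Adv. Stud. Pure Math. {\bf 19} (1989).

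\end{thebibliography}

\end{document}
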